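\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\step}[2]{\medskip\noindent\textbf{#1} \emph{#2}\par\smallskip}

\title{Space-Filling Curves of Least Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Peano continuum, Hahn--Mazurkiewicz theorem, finite-to-one map, local cut point, topological Euler tour}
\subjclass[2020]{Primary 54F15, 54C10; Secondary 54F45, 05C45, 05C70}

\begin{document}

\begin{abstract}
Every Peano continuum $X$ is a continuous image of the circle. We determine how often such a map must visit a point. For every $k\ge 3$, we show that $X$ is an at most $k$-to-one image of the circle if and only if $\dim X<k$ and the finite subsets of $X$ satisfy a counting condition of Tutte type. This gives a formula for the least multiplicity of every Peano continuum of dimension at least two. If $X$ has no local cut points, the least multiplicity is $\dim X+1$ in every dimension. We also characterise the finite-dimensional spaces that are finite-to-one images of the circle.
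\end{abstract}

\maketitle

\section{Introduction}

\subsection{The multiplicity problem}
By the Hahn--Mazurkiewicz theorem, every Peano continuum can be traced by a closed curve. The theorem does not say how often the curve has to return to the same point. Call a map \emph{at most $k$-to-one} if each point has at most $k$ preimages. For a non-degenerate Peano continuum $X$, let $\mu(X)\le\infty$ be the least $k$ for which there is an at most $k$-to-one continuous surjection $S^1\to X$.

Two lines of research bear on this number. The first is topological. Hilbert \cite{Hi} remarked in 1891 that the square can be filled by a curve with at most triple points. Hurewicz's theory of dimension-raising maps \cite{Hu} (see also \cite{DM}) shows that multiplicity $n+1$ is unavoidable in dimension $n$. This bound can always be attained if the domain is a Cantor set, but a connected domain is harder to deal with. For cubes, curves attaining it are constructed by Humke, Huynh and Vo \cite{HHV}.

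The second line is combinatorial. In a finite graph, a closed walk covering all edges may be forced to repeat some of them for reasons of parity. Economical parametrisations of more general spaces were studied by N\"obeling \cite{No} for regular curves, and by Harrold \cite{Ha1,Ha2}, Ward \cite{Wa} and Bula, Nikiel and Tymchatyn \cite{BNT} for Peano continua. Diestel and K\"uhn \cite{DK} and Georgakopoulos \cite{Ge} treated Euler tours of infinite graphs. Gartside and Pitz \cite{GP} united these theories, and trace the underlying problem back to Hilbert's remark. For general Peano continua, these results control a map over the free arcs or over a dense set, and give no bound at the remaining points.

We show that, for $k\ge3$, dimension and parity account for all obstructions to $\mu(X)\le k$.

\subsection{The characterisation}
For $x\in X$, let $b(x)$ be the supremum of the number of components of $U\setminus\{x\}$, over all connected open neighbourhoods $U$ of $x$. This number of components does not decrease when $U$ shrinks. So if $b(x)$ is finite, it is attained by all small $U$, and we call the germs of the components the \emph{branches} at $x$. Points with $b(x)\ge2$ are the \emph{local cut points}. We call $X$ \emph{finitely branched} if $b(x)<\infty$ for all $x$. If $S\subseteq X$ is finite and $C$ is a component of $X\setminus S$, let $b(C)$ be the number of branches at points of $S$ that lie in $C$.

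\begin{theorem}\label{main}
For a Peano continuum $X$ and an integer $k\ge3$, the following are equivalent:
\begin{enumerate}
\item[(i)] $X$ is an at most $k$-to-one image of the circle;
\item[(ii)] $\dim X\le k-1$, $X$ is finitely branched, and every non-empty finite $S\subseteq X$ satisfies
\begin{equation}\tag{$*_k$}
\sum_{C}\Big\lceil \frac{b(C)}2\Big\rceil\le k\,|S|,
\end{equation}
where $C$ runs over the components of $X\setminus S$.
\end{enumerate}
\end{theorem}

Thus, for finitely branched $X$,
\[
\mu(X)=\max\Big\{\dim X+1,\ \sup_S\Big\lceil \frac1{|S|}\sum_C\Big\lceil \frac{b(C)}2\Big\rceil\Big\rceil\Big\}
\]
whenever the right-hand side is at least $3$, and in particular whenever $\dim X\ge2$.

The condition is not local. Take twelve discs, choose $j$ points in each, and identify corresponding points. For $j=1,2,3$ the resulting spaces look alike locally, but their least multiplicities are $12$, $6$ and $8$. If the discs are glued along an arc instead, the least multiplicity is $3$, by the next result.

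\begin{theorem}\label{nocut}
If a Peano continuum $X$ has no local cut points, then $\mu(X)=\dim X+1$.
\end{theorem}

This covers, for example, all compact connected manifolds of dimension at least two, the Sierpi\'nski carpet and the Menger compacta of positive dimension. Our construction also gives pointwise bounds.

\begin{theorem}\label{finite}
Let $X$ be a Peano continuum that is a countable union of finite-dimensional compacta. Then $X$ is a finite-to-one image of the circle if and only if it is finitely branched. In that case the map $f$ can be chosen so that
$|f^{-1}(x)|\le\max\{3,\dim X+1,b(x)\}$ for all $x\in X$.
\end{theorem}

For $k=2$, condition (ii) is still necessary, but we do not know whether it is sufficient when $X$ has local cut points; see Section~\ref{outlook}.

\subsection{Proof strategy}
In Section~\ref{secEuler} we construct Euler tours in Peano continua whose edge cuts are even. In Section~\ref{secUnfold} we use $(*_k)$ and Tutte's $1$-factor theorem to replace $X$ by such a continuum $Y$, with a monotone map $Y\to X$. An Euler tour of $Y$ still has uncontrolled multiplicity outside the edges, and the main work is to remove this excess. Section~\ref{secGP} proves a general position theorem: edge-disjoint arcs in $Y$ can be moved, staying edge-disjoint, until no three of them meet. Section~\ref{secGeneric} combines this with dimension theory to show that a generic Euler tour has the required multiplicity. The use of Baire category follows \cite{Ha1,GP}.

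\subsection{Notation and essentials}\label{ess}
All spaces are metric, all maps are continuous, and $X$ is non-degenerate. A \emph{zero-sequence} is a countable family in which, for each $\eps>0$, only finitely many members have diameter above $\eps$.

An \emph{edge set} of a Peano continuum $Y$ is a family $E$ of disjoint open subsets homeomorphic to $(0,1)$. In contrast to \cite{GP}, edges need not be maximal and need not exhaust the free arcs. For $F\subseteq E$ write $Y-F=Y\setminus\bigcup F$. The \emph{ground space} is $Y-E$. An \emph{edge cut} consists of the edges joining a clopen subset of the ground space to its complement. As in \cite[Chapter 1]{GP}, the edges form a zero-sequence, each has one or two endpoints, and edge cuts are finite. For finite $F$, the space $Y-F$ has finitely many components, all locally connected. We call $(Y,E)$ \emph{even} if for every finite $F$, each component of $Y-F$ is left by an even number of edges of $F$. Equivalently, all edge cuts are even.

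A \emph{trail} is a map from a finite disjoint union of intervals and circles to $Y$, non-constant on each circle, which sends endpoints to the ground space and under which every point of an edge has connected or empty preimage. So a trail runs through each edge once or not at all. It is \emph{closed} if its domain consists of circles. An \emph{Euler system} is a surjective closed trail, and an \emph{Euler tour} is an Euler system with domain $S^1$.

Running once through a given edge $e$ is preserved under uniform limits $g_n\to g$ of closed curves. Indeed, suppose two times at which $g=p\in e$ were separated by two times at which $g\ne p$. Then a short subinterval of $e$ around $p$ would have disconnected preimage under $g_n$ for large $n$. In particular, the Euler tours form a complete space in the supremum metric.

Given a path $g\colon[0,1]\to Y$ with distinct ends, take a minimal closed set $A\ni0,1$ such that $g$ agrees at the two ends of each complementary interval. Then $g(A)$ is an arc, and the complementary intervals give a zero-sequence of closed curves meeting it. We call this \emph{erasing loops}. Conversely, a zero-sequence of closed curves meeting a curve can be \emph{inserted} into it, in arbitrarily short total time \cite[Chapter 1]{GP}.

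\subsection{Necessity}\label{nec}
We end the introduction with the easy implication.

\begin{proof}[Proof of (i)$\Rightarrow$(ii) in Theorem~\ref{main}, for all $k\ge2$]
Let $f\colon S^1\to X$ be onto, and let $f^{-1}(x)$ be finite. By compactness, each component of $U\setminus\{x\}$, for $U$ a connected open neighbourhood of $x$, contains the image of a short interval ending at a point of $f^{-1}(x)$. Hence $b(x)\le2|f^{-1}(x)|$. If $f$ is at most $k$-to-one, then $f^{-1}(S)$ cuts the circle into at most $k|S|$ intervals. Each has two ends, so at least $b(C)/2$ of them are mapped into $C$. This is $(*_k)$.

For the dimension we use Hurewicz's theorem that the image of a zero-dimensional separable space under a closed, at most $j$-to-one map has dimension at most $j-1$ \cite[\S1.12]{En}. Choose a minimal closed $K\subseteq S^1$ with $f(K)=X$. Given an open set $U\ni x$, let $J$ be a finite union of closed intervals with $f^{-1}(x)\subseteq\operatorname{int}J$ and $f(J)\subseteq U$. Then $X\setminus f(K\setminus\operatorname{int}J)$ is a neighbourhood of $x$ inside $U$, with boundary in
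$L=f(K\cap J)\cap f(K\setminus\operatorname{int}J)$.
By minimality, $K\cap J\cap f^{-1}(L)$ contains no interval. This set maps onto $L$, and each point of $L$ outside the finite set $f(\partial J)$ has at most $k-1$ preimages in it. So $\dim L\le k-2$, and $\dim X\le k-1$.
\end{proof}

\section{Euler Tours}\label{secEuler}

\subsection{Overview}
Our starting point is the following statement.

\begin{theorem}\label{euler}
Every even Peano continuum $(Y,E)$ has an Euler tour.
\end{theorem}

When $E$ consists of all free arcs, this is the edge-wise form of the Eulerianity Conjecture of \cite{GP}, where it is established in dimension one and for two further classes. We need it without restrictions, so we give a full proof. The plan is to find equicontinuous Euler tours in finite approximations of $Y$.

\subsection{Finite graphs in a compactum}
Fix a compactum $Y$. Graphs may have loops and parallel edges, and a graph is \emph{even} if all its degrees are even. When a graph, or just its vertex set, is mapped to $Y$, diameters refer to images.

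\begin{lemma}\label{forest}
For every $\eps>0$ there is $\eta>0$ with the following property. Let $H$ be a finite graph whose vertices are mapped to $Y$, and call some vertices roots. If every vertex is joined to a root by a path of diameter less than $\eta$, then $H$ has a spanning forest in which every tree has exactly one root and diameter less than $\eps$.
\end{lemma}

\begin{proof}
Take an $\eps/8$-net $y_1,\dots,y_n$ and put $\varphi(y)=(d(y,y_i))_i\in\mathbb R^n$. In the maximum norm, $\varphi$ is $1$-Lipschitz and $d(y,y')\le\|\varphi(y)-\varphi(y')\|+\eps/4$. Tile $\mathbb R^n$ by half-open cubes of side $2\eta$. Colour them with $1,\dots,2^n$ so that touching cubes have different colours.

For each vertex $v$, choose a path $P_v$ as in the hypothesis and give it the colour of $\varphi(v)$. Start from the roots. For $i=1,2,\dots$ in turn, extend the forest to all vertices on paths of colour $i$, using only edges of these paths. The successive edges on the way from a vertex to its root then lie on paths $P_{v_1},P_{v_2},\dots$ of non-increasing colours, with $d(v_j,v_{j+1})<2\eta$. The points $\varphi(v_j)$ change cube only when they change colour. So the way to the root has diameter at most $\eps/4+(2^{n+1}+2)\eta$, which is below $\eps/2$ for small $\eta$.
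\end{proof}

\begin{lemma}\label{trails}
For every $\eps>0$ there is $\eta=\eta(\eps)>0$ with the following property. If a finite even graph $G$ mapped to $Y$ is a union of $N$ connected subgraphs of diameter less than $\eta$, then its edges can be partitioned into at most $N^2$ trails of diameter less than $\eps$.
\end{lemma}

\begin{proof}
Choose $\rho$ small compared with $\eps$, and cover $Y$ by balls $B_\rho(y_1),\dots,B_\rho(y_n)$. Choose $\delta$ with $2\cdot5^n\delta<\rho$, and $\eta$ small compared with $\delta$. Pick one root in each of the $N$ subgraphs.

We delete all edges in $n$ rounds, discarding non-roots when they become isolated. After round $i$, all non-roots will have even degree, no edge will meet the first $i$ balls, and there will be a spanning forest whose trees have one root each and diameter at most $5^i\delta$. Lemma~\ref{forest} gives this for $i=0$.

In round $i+1$, call a tree \emph{near} if it meets $B_{2\rho}(y_{i+1})$, and \emph{far} otherwise. Take all non-forest edges with both ends in near trees. Working from the leaves to the roots, add edges of near trees until the chosen set has even degree at every non-root. Delete this set. It splits into cycles and paths between roots, all inside $B_{3\rho}(y_{i+1})$.

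Let $C$ be a component of what is left of a near tree, other than a lone root. It has a non-root vertex of degree at most one in $C$. That vertex has positive even degree in the remaining graph, so it sends an edge to a far tree. If $C$ has no root, attach it by this edge. The new trees have diameter at most $5^{i+1}\delta$. Every remaining edge lies within $2\cdot5^i\delta$ of a far tree, and so misses $B_\rho(y_{i+1})$. This completes the round.

We have split $G$ into connected pieces of diameter at most $6\rho$ whose odd vertices are roots. Apply Lemma~\ref{forest} to the incidence graph of vertices and pieces, placing each piece at one of its vertices. If $\rho$ is small enough, this groups the pieces into at most $N$ connected subgraphs of diameter less than $\eps$. Each has at most $N$ odd vertices, so it splits into at most $N$ trails.
\end{proof}

\subsection{Passing to the limit}

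\begin{proof}[Proof of Theorem~\ref{euler}]
Let $E_1\subseteq E_2\subseteq\cdots$ be finite sets with union $E$. Cover $Y-E_n$ by finitely many arcwise connected closed subsets of diameter less than $1/n$. As vertices, take the endpoints of the edges in $E_n$, a point in each of these sets, and a point in each non-empty intersection of two of them. For each set, join any two of its vertices by a pair of parallel edges, mapped to a path in the set. Add the edges of $E_n$, subdivided into arcs of diameter less than $1/n$.

Each component of $Y-E_n$ contains an even number of odd vertices. Pair them up and add further copies of edges along paths within the component. We obtain a connected even graph $G_n$, mapped to $Y$, which is $1/n$-dense and covers each edge of $E_n$ exactly once. Now $Y$ is a finite union of arbitrarily small connected sets. Hence for every $\eta$ there is $N(\eta)$ such that, for all large $n$, the graph $G_n$ is a union of $N(\eta)$ connected subgraphs of diameter less than $\eta$.

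Choose $\eps_j\to0$ with $3\eps_{j+1}\le\eta(\eps_j)$, and put $N_j=N(\eps_{j+1})$. Fix $L$ and a large $n\ge L$. For $j=L,L-1,\dots,0$ we partition the edges of $G_n$ into a family $\T_j$ of at most $N_j^2$ trails of diameter less than $\eps_j$. Lemma~\ref{trails} provides $\T_L$.

Given $\T_{j+1}$, form a graph $H_{j+1}$ from disjoint paths, one for each trail. Identify ends that coincide in $G_n$, and for any two trails with a common vertex identify one pair of corresponding vertices. This graph is even and connected. It is a union of $N_j$ connected subgraphs of diameter less than $3\eps_{j+1}$: for each of the $N_j$ subgraphs covering $G_n$, take the trails that share an edge with it. Lemma~\ref{trails} applied to $H_{j+1}$ gives $\T_j$. Finally, form $H_0$ from $\T_0$ in the same way, and let $g_L$ be an Euler tour of it.

A trail in $H_{j+1}$ can pass from one path to another only at an identified vertex. So the trails of $\T_j$ consist of boundedly many subtrails of members of $\T_{j+1}$, the bound depending only on $j$. Consequently, for $j\le L$, the tour $g_L$ is a concatenation of at most $c_j$ trails of diameter less than $\eps_j$, where $c_j$ is independent of $L$ and $n$. Parametrise $g_L$ by a circle of length $1$ so that each of these trails takes time at least $2^{-j-1}/c_j$. Then the $g_L$ are equicontinuous. By the Arzel\`a--Ascoli theorem and Section~\ref{ess}, a subsequence converges to an Euler tour.
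\end{proof}

We shall apply Theorem~\ref{euler} to what is left after some arcs have been removed. The next lemma adapts the results of \cite[Chapters 4 and 5]{GP} on sparse edge sets.

\begin{lemma}\label{rest}
Let $P\subseteq Y$ be the image of a trail $g$, and let $a$ be a piecewise injective trail in $P$ with the same endpoints as $g$, counted with multiplicity. Let $R$ be $P$ minus the edges used by $a$. Then the non-trivial components of $R$ form a zero-sequence of even Peano continua. Every component of $R$ meets $a$ or is a component of $P$.
\end{lemma}

\begin{proof}
Let $Z$ be the boundary of the union of the edges used by $a$. It is a finite union of closed nowhere dense subsets of arcs, so it is zero-dimensional. The set $R\setminus Z$ is open in $P$ and hence locally connected. This gives the last assertion.

Infinitely many components of diameter at least $\eps$ would accumulate on a non-degenerate continuum, and so at a point of $R\setminus Z$, which is impossible. A continuum that is not locally connected fails to be so throughout some non-degenerate subcontinuum \cite[5.13]{Na}. Hence the components are Peano continua.

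Since $g$ and $a$ have the same endpoints, they cross each edge cut of $P$ with the same parity. So each cut contains an even number of edges of $R$. Now let $F$ be a finite set of edges of $R$, and let $C$ be a component of $R-F$. Choose a clopen subset of $R-F$ that contains $C$ and no further endpoint of an edge in $F$. It defines a cut of $P$ whose edges in $R$ are exactly the edges of $F$ leaving $C$. Their number is therefore even.
\end{proof}

\section{Unfolding the Local Cut Points}\label{secUnfold}

\subsection{Even weightings}
In this section $X$ is finitely branched. A \emph{weighting} on a countable set $D\subseteq X$ gives a weight $m(\beta)\in\{1,2\}$ to each branch $\beta$ at a point of $D$. Let $m(x)$ be the total weight at $x$. The weighting is \emph{even} if every $m(x)$ is even and if, for every finite $S\subseteq D$ and every component $C$ of $X\setminus S$, the branches at $S$ lying in $C$ have even total weight. For example, $m\equiv2$ is even.

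The following is a parity factor statement in the spirit of Lov\'asz \cite{Lo}. We derive it from Tutte's theorem \cite{Tu}: a finite graph $H$ has a perfect matching unless, for some vertex set $Z$, the graph $H-Z$ has more than $|Z|$ components of odd order.

\begin{lemma}\label{weights}
If $(*_k)$ holds for all $S$, then every countable $D\subseteq X$ has an even weighting with $m(x)\le2k$ for all $x\in D$.
\end{lemma}

\begin{proof}
The requirements for a finite set $S$ imply those for its subsets, so by compactness it suffices to treat one $S$. Applying $(*_k)$ to singletons gives $b(s)\le2k$.

Form a graph $H$ from disjoint cliques. For $s\in S$, the clique $V_s$ has $2k-b(s)$ vertices. For each component $C$ of $X\setminus S$, the order of $V_C$ has the parity of $b(C)$ and exceeds the number of cliques. Join $V_s$ completely to $V_C$ if a branch at $s$ lies in $C$.

Suppose $Z$ is a minimal set violating Tutte's condition. Vertices in the same clique have the same closed neighbourhood, so by minimality $Z$ is a union of our cliques. It contains no $V_C$, as these are too large. Put $S'=\{s:V_s\subseteq Z\}$. The components of $H-Z$ correspond to the components $C'$ of $X\setminus S'$, and have orders congruent to $b(C')$ modulo $2$. If $S'=\emptyset$, there is no odd one. Otherwise, $(*_k)$ for $S'$ says that the number of odd ones is at most $2k|S'|-\sum_{s\in S'}b(s)=|Z|$. This is a contradiction.

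So $H$ has a perfect matching. Whenever it has an odd number of edges between $V_s$ and $V_C$, give weight $2$ to one branch at $s$ lying in $C$. Give weight $1$ to all other branches. The number of matching edges leaving a clique is at most its order and has the same parity. Hence these weights are as required.
\end{proof}

\subsection{The unfolding}
A \emph{pass} through a point $y$ is a path that visits $y$ exactly once, and not at an end. It is \emph{essential} if it arrives and leaves through different branches.

\begin{defn}
An even, finitely branched Peano continuum $(Y,E)$ is \emph{tame} if
\begin{enumerate}
\item[(T1)] no point has three edge-disjoint essential passes, and
\item[(T2)] an arc that misses all edges contains only countably many local cut points.
\end{enumerate}
\end{defn}

We first choose a countable set $D\subseteq X$. Let $U$ range over a countable base of connected open sets, and let $p,q,s\in U$ range over a countable dense set. At most one point separates $p,q,s$ pairwise in $U$. So only countably many points have $b(x)\ge3$, and we put them all in $D$. The set $C(U,p,q)$ of points with $b(x)=2$ that separate $p$ from $q$ in $U$ lies on any fixed $p$--$q$ arc in $U$. Add to $D$ a countable subset of $C(U,p,q)$ such that every other point of $C(U,p,q)$ is a limit of this subset from both sides along the arc.

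Now let $m$ be an even weighting on $D$. For $x\in D$, define a finite graph $G_x$. Take a cycle with $m(x)/2$ vertices, and a further vertex $q_\beta$, called a \emph{terminal}, for each branch $\beta$ at $x$. Join $q_\beta$ to the cycle by $m(\beta)$ edges, called \emph{legs}, so that every vertex of the cycle has degree four.

For finite $S\subseteq D$, compactify $X\setminus S$ by one point $q_\beta$ for each branch at $S$, and attach the graphs $G_x$, $x\in S$, at these points. This gives a Peano continuum $X_S$. Let $Y$ be the inverse limit of the $X_S$ under the maps collapsing graphs $G_x$, and let $\pi\colon Y\to X$ be the projection. Its fibres are the graphs $G_x$ and single points. Let $E$ consist of the edges of all the $G_x$.

\begin{lemma}\label{unfold}
The pair $(Y,E)$ is tame, and $\dim\pi^{-1}(F)\le\max\{1,\dim F\}$ for every closed $F\subseteq X$.
\end{lemma}

\begin{proof}
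An inverse limit of Peano continua with monotone bonding maps is a Peano continuum, and its projections are monotone \cite{Ca}. So branches are preserved at points outside $D$, and the branches at $q_\beta$ are $\beta$ and the legs. For finite $S$, contracting the components of $Y$ minus the edges of the $G_x$, $x\in S$, gives an even graph because $m$ is even. Hence $(Y,E)$ is even. The dimension bound holds in each $X_S$ by the sum theorem, and passes to the inverse limit \cite[\S\S1.5, 1.13]{En}.

Property (T1) holds on each $G_x$, since an essential pass through a terminal uses a leg. Consider a point $y$ over some $x\notin D$ with $b(x)=2$. Choose $U,p,q$ so that $U\setminus\{x\}$ has two components, containing $p$ and $q$ respectively. Take finitely many short paths ending at $y$ through the branch of $p$. Join the projections of their initial points to $p$ by arcs in $U\setminus\{x\}$. Choose $z\in D\cap C(U,p,q)$ between $p$ and $x$, so close to $x$ that it misses these arcs.

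Then $z$ separates those initial points from $x$ in $U$. So each of our paths uses one of the at most two legs of $G_z$ on the side of $p$. The same holds for $q$. This proves (T1) at $y$. It also shows that every arc containing $y$ meets an edge. Since the graphs $G_x$ have only countably many vertices in total, (T2) follows.
\end{proof}

\section{General Position for Edge-Disjoint Arcs}\label{secGP}

\subsection{Overview}
From now on $(Y,E)$ is tame. A \emph{skeleton} is a closed trail $\alpha\colon M\to Y$ together with a subdivision of $M$ into finitely many intervals on which $\alpha$ is injective. Their images are the \emph{arcs} of $\alpha$, and the images of the subdivision points are its \emph{corners}. We require that the corners are distinct, and that each has only one branch or lies inside an edge. In the latter case we regard the edge as subdivided there.

The \emph{load} of a point is the number of arcs containing it. During proofs, arcs are temporarily replaced by other paths, and then the load counts all visits. Erasing loops restores a skeleton without raising any load.

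A \emph{change in} an open set $O$ replaces each arc $a$ that meets $O$ by an arc in $a\cup O$ with the same ends, so that the result is again a skeleton. We say that something is achieved by a \emph{small} change if each new arc can be kept in any prescribed neighbourhood of the old one.

\begin{theorem}[General position]\label{gp}
Let $\alpha$ be a skeleton, and let $K\subseteq O\subseteq Y$ with $K$ compact and $O$ open. By a small change in $O$ we can arrange that all points of $K$ have load at most $2$, and that those of load $2$ form an at most zero-dimensional set.
\end{theorem}

Our basic tool is the following. Suppose finitely many paths visit $y$ finitely often. Near $y$ they consist of finitely many \emph{halves}, that is, short paths ending at $y$. Divide the halves in one branch into two non-empty classes. The branch is represented by arbitrarily small arcwise connected sets. So arbitrarily close to $y$ there are arcs, possibly degenerate, that avoid $y$, join the two classes, and meet the given paths only in their ends. We call them \emph{links}. A link uses no edge of the given paths.

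\subsection{Relieving a single point}

\begin{lemma}\label{point}
Let $r\ge3$, and let $W$ be an open neighbourhood of a point $x$. Suppose that $x$ has load at most $r$, that all other points of $W$ have load less than $r$, and that some arc passes through $x$ inessentially. Then a small change in $W$ lowers the load of $x$ and keeps all other loads in $W$ below $r$.
\end{lemma}

\begin{proof}
We may take $W$ as small as we like. Let $\beta$ be the branch containing both halves of the given arc. Choose the halves at $x$ inside $W$, call those in $\beta$ \emph{lanes}, and label each lane by its arc. There are at most $r$ labels, and some label occurs twice.

We shall repeatedly replace the lanes by piecewise injective paths in $W$ with the same initial points and labels, which reach $x$ only at their end, through $\beta$. The whole curve will remain a trail, and all loads in $W\setminus\{x\}$ will remain below $r$.

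At any stage, let $R$ be $Y$ minus the edges in use. By Theorem~\ref{euler}, Lemma~\ref{rest} applies to $R$ with $P=Y$. Call a point \emph{critical} if its load is $r-1$. Call a path, possibly constant, \emph{free} if it lies in $R\setminus\{x\}$ and visits no critical point except at its ends.

Two lanes are \emph{adjacent} if they have common points other than $x$ arbitrarily close to $x$. The components of this graph on the lanes are \emph{clusters}. Exchanging the tails of two lanes at a common point alters no load. By doing so at points successively closer to $x$, we can permute the labels within each cluster at will.

\step{Claim 1.}{We are done if two distinct lanes $h,h'$ are joined by free paths arbitrarily close to $x$, and some label occurs twice in the union of their clusters.}

If the label occurs twice in one cluster, take for $h,h'$ two adjacent lanes of that cluster. In either case, permute the labels so that $h$ and $h'$ have the same label. Join them by an arc inside a free path beyond all the exchanges, and drop their tails. Loads rise only at non-critical points, and only by one. After erasing loops, this label avoids $x$. This proves the claim.

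\medskip
So assume that Claim 1 never applies. Then the labels in a cluster are distinct. Moreover, every cluster has fewer than $r$ lanes. Otherwise it would carry all labels, and the links joining it to the remaining lanes would satisfy Claim 1.

Let $N$ be the component belonging to $\beta$ of a small punctured neighbourhood of $x$. Choose it so that the curve meets $N$ only in injective final segments of lanes, only adjacent lanes meet in $N$, and
\begin{equation}\tag{$\dagger$}
\text{no free path in $N$ joins two lanes whose clusters together repeat a label.}
\end{equation}
Every critical point of $N$ then lies on all lanes of a cluster with $r-1$ lanes. Call such clusters \emph{large}.

\step{Claim 2.}{Divide the lanes into two non-empty classes. By a modification arbitrarily close to $x$, we can make two lanes of different classes meet there, at a point other than $x$.}

We may assume that each cluster lies in one class. Let $H,H'$ be the unions of the classes, and take links $\lambda_n\to x$ between them. Let $Q_n$ be the path component of $\lambda_n$ in $R\cap N$. Two large clusters have $2r-2>r$ lanes between them, so they share a label. Hence, by $(\dagger)$, $Q_n$ contains critical points of at most one large cluster. After passing to a subsequence and naming the classes suitably, $H'$ contains no critical point of any $Q_n$.

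\smallskip
\emph{Finding an unused trail.} For large $n$ there is a trail $\tau$ in $Q_n\cup\{x\}$, as close to $x$ as we like, of the following kind. It starts in $H\setminus\{x\}$ and visits $H'\setminus\{x\}$. It either is closed and avoids $x$, or reaches $x$ exactly at its end.

Suppose first that infinitely many $\lambda_n$ lie in components of $R$ that miss $x$. By Lemma~\ref{rest} these components converge to $x$, and an Euler tour of one of them will do. Otherwise, let $\ell$ be an Euler tour of the component containing $x$. Write the end of $\lambda_n$ in $H'$ as $\ell(t_n)$, and let $I_n$ be the component of $S^1\setminus\ell^{-1}(x)$ containing $t_n$. After passing to a subsequence, there are two cases.
\begin{itemize}
\item The $I_n$ are distinct, so $\ell(I_n)\to x$. Follow $\lambda_n$ from $H$ until it first meets $\ell(I_n)$. Then follow $\ell$ through $t_n$ to an end of $I_n$.
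\item The $I_n$ are equal, and $t_n$ tends monotonically to an endpoint $t$ of this interval. Follow $\lambda_n$ from $H$ until it first meets $\ell([t_n,t))$. Then follow $\ell$ to $t$, passing $t_j$ for all large $j$.
\end{itemize}

\emph{Cutting it down.} Let $y'$ be the first point of $\tau$ in $H'$, on a lane $h'$. Let $y$ be the last point in $H$ before it, on a lane $h$. Follow $\tau$ from $y$ to $y'$ and onwards, cyclically if $\tau$ is closed, until it first returns to $h$, at a point $v$. Possibly $v=x$. Erase loops before and after $y'$ separately. This gives a trail $\sigma$ consisting of two arcs, the first of which meets the lanes only in its ends.

No interior point of $\sigma$ is critical. Indeed, let $w$ be the first one, belonging to a large cluster $\mathcal K$. Then $h\notin\mathcal K$ because $w\notin h$, and $h'\notin\mathcal K$ because $w\notin H'$. Two of the $r+1$ lanes in $\mathcal K\cup\{h,h'\}$ share a label. But $y$, $y'$ and $w$ are pairwise joined by free subpaths of $\sigma$, contrary to $(\dagger)$. So adding $\sigma$ keeps all loads along its interior below $r$: a point visited twice by $\sigma$ lies on no lane, and $2\le r-1$.

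\smallskip
\emph{Using it.} If $v\ne y$, replace the segment of $h$ between $y$ and $v$ by $\sigma$, suitably oriented. If $v=y$ is not critical, insert $\sigma$ into $h$. In both cases the new lane meets $h'$ at $y'$.

Finally, let $v=y$ be critical. There are three kinds of halves at $y$: the $r-1$ incoming halves of lanes, the $r-1$ outgoing ones, and the two ends of $\sigma$. All these lanes belong to the first class. As $r-1\ge2$, we can form three edge-disjoint passes, one for each pair of kinds. By (T1), some branch at $y$ contains halves of different kinds. Take a link between two such halves, very close to $y$.

If the link joins an incoming half to an outgoing one, let one lane bypass $y$ along it. Let the others continue through $y$, and insert $\sigma$ into one of them. If the link joins a lane to an end of $\sigma$, insert $\sigma$ into this lane, oriented so that the link cuts off one of the two visits to $y$. In both cases the load of $y$ is again $r-1$, and a lane of the first class visits $y'$. This proves Claim 2.

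\medskip
Apply Claim 2 infinitely often to every partition of the lanes into two classes. Each time, modify only final segments beyond the meetings already arranged, and let these segments shrink to $x$. The lanes converge to paths ending at $x$, and the loads off $x$ stay below $r$. In the limit all lanes form one cluster, in which some label occurs twice. The argument of Claim 1, with a constant free path, finishes the proof.
\end{proof}

Applying the lemma repeatedly, each time with $r$ larger than all loads, shows that \emph{a small change removes all inessential passes through a given point}.

\subsection{Proof of the general position theorem}

\begin{proof}[Proof of Theorem~\ref{gp}]
Delete from $O$ the corners outside $K$. By the last remark, we may assume that the remaining corners in $O$ have load $2$. Small changes preserve this.

Suppose that all loads on $K$ are at most $r$, where $r\ge2$. Shrink $O$ so that the same holds on $O$, and let $T$ be the set of points of $O$ with load $r$. Then $T$ is closed in $O$, and the set of arcs through a point is locally constant on $T$. Step 1 proves the theorem if $r=2$. For $r\ge3$ we shall bring all loads on $K$ below $r$, so that the theorem follows by induction.

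\step{Step 1.}{We may assume that $T$ is at most zero-dimensional.}

An arc $L\subseteq T$ misses all edges, and near an interior point of $L$ the skeleton coincides with $L$. If such a point has only one branch, a link between its two sides lets one of the arcs bypass it. By (T2) there is a sequence of such points that is dense in every arc of $T$. Treat them in turn, skipping those that are no longer interior to an arc of the current set $T$. Choose the links and the bypassed segments to form a zero-sequence. The segments are disjoint, and so are the interiors of the links. In the limit we therefore have a skeleton for which $T$ contains no arc. Being a locally closed subset of finitely many arcs, $T$ is then at most zero-dimensional.

\medskip
Now let $r\ge3$, and choose a compact, relatively open $T^*\subseteq T$ containing $T\cap K$. For the current curve, let $T_1$ be the set of points of $T^*$ that still have load $r$. Call a clopen set $C\subseteq T_1$ a \emph{chain} if there are $r$ disjoint intervals in $M$, with ends mapped outside $T_1$, whose images meet $T_1$ exactly in $C$ and which, suitably oriented, visit the points of $C$ in the same order.

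\step{Step 2.}{Without raising any load, we may arrange that $T_1$ is a finite disjoint union of chains.}

Subdivide the arcs, at points outside $T^*$, into very short arcs $a_1,\dots,a_n$. Let $\Lambda$ be their disjoint union, with the $r$ copies of each point of $T^*$ identified. Call the components of the sets $a_i\setminus T^*$ \emph{gaps}, and give them summable positive weights. The compactum $\Lambda$ is graph-like, so all its subcontinua are locally connected \cite{EGP} and hence arcwise connected.

Consider families of arcs $a_i'\subseteq\Lambda$ that share no gap, where $a_i'$ has the ends of $a_i$ and $a_i'\cap T^*\subseteq a_i$. Some such family has least total weight. Indeed, from a minimising sequence we can extract a subsequence along which the use of each gap stabilises and the arcs converge in the Hausdorff metric, and then take arcs inside the limit continua.

Replace the $a_i$ by the images in $Y$ of a minimal family. No load rises. The modification is small and takes place in $O$, because every gap newly used by $a_i'$ is short and has its ends in $a_i\cap T^*$.

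Let $x\in T_1$. The points of $T^*$ near $x$ lie on the same $r$ arcs $a_i$. Take short subarcs around $x$ of the corresponding $a_i'$. We claim that any two of them, $a$ and $b$, visit their common points in $\Lambda$ in the same or the opposite order. If not, then after reorienting there are common points with $p<q<s$ on $a$ and $q<p<s$ on $b$. Replace $a[p,s]$ by $b[p,s]$, and $b[q,s]$ by $a[q,s]$, and erase loops. This is allowed and saves the gaps between $p$ and $q$, contradicting minimality.

So the $r$ subarcs order a neighbourhood of $x$ in $T_1$ consistently, and a small clopen order interval around $x$ is a chain. Every clopen subset of a chain is a finite disjoint union of chains. Step 2 now follows by compactness.

\step{Step 3.}{Every chain can be reduced to a single point, without creating a new point of load at least $r$.}

Let $C$ be a chain with last point $z$. Let $c_1,\dots,c_r$ be its paths, each starting shortly before the first point of $C$ and ending at $z$. We may replace them by any edge-disjoint paths from the same initial points to $z$ that use no edge of the rest of the curve.

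Fix $t^*\in C\setminus\{z\}$. For each $x\le t^*$ in $C$, property (T1) provides a tiny link from a point of some $c_i$ before $x$ to a point of some $c_j$ after $x$. Say that this link \emph{spans} $t\in C$ if the same is true with $t$ in place of $x$. This is an open condition on $t$, so finitely many links span all $t\le t^*$.

We sweep along $C$. At \emph{stage} $t\in C$ we have $r$ paths from the initial points to $t$, made of parts of links and parts of the $c_i$ before $t$, which continue along the $c_i$ after $t$. The whole curve is a trail. All points of $C$ before $t$ have load less than $r$, and no load has risen except from $0$ to $1$. The original paths give the stage $t=\min C$.

If $t\le t^*$, take a link from $c_i$ to $c_j$ that spans $t$. Let $\rho$ be the path that follows $c_i$ from its initial point to the link and then follows the link. It avoids $t$. Consider the last time at which $\rho$ lies on one of our $r$ paths to $t$. Divert that path there along the rest of $\rho$, and then along $c_j$ to the first point $t'\in C$ at or after the end of the link. Continue the other $r-1$ paths from $t$ to $t'$ along the $c_l$ with $l\ne j$.

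The points of $C$ from $t$ up to, but excluding, $t'$ now have load $r-1$. The newly used part of $\rho$ avoids all $r$ old paths to $t$, so it repeats no edge. Its points have at most their original load, or load $1$ if they lie inside the link. Those that lie in $C$ have load $1$. Thus we have reached stage $t'$. The link spans no point from $t'$ on, so after finitely many steps we pass $t^*$.

If $z$ has a predecessor in $C$, take it as $t^*$. Otherwise repeat the sweep on the remaining part of the chain, with new links and with $t^*\to z$. The modified parts shrink to $z$, so the paths converge, and in the limit only $z$ has load $r$.

\medskip
The chains and links can be taken arbitrarily small. Treat the chains one after another, and then erase loops. Only finitely many points of $T^*$ now have load $r$, and all other points near them have smaller load. By (T1), each of them has an inessential pass. Lemma~\ref{point} lowers their loads, after which all loads on $K$ are below $r$.
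\end{proof}

\section{Generic Euler Tours}\label{secGeneric}

\subsection{Overview}
We continue to assume that $(Y,E)$ is tame. By Theorem~\ref{euler}, its Euler tours form a non-empty complete metric space.

\begin{theorem}\label{generic}
Let $k\ge3$, and let $F\subseteq Y$ be closed with $\dim F\le k-1$. Then the Euler tours $f$ with $|f^{-1}(y)|\le k$ for all $y\in F$ form a comeagre set.
\end{theorem}

To prove this we split a tour into a skeleton and small loops. The skeleton is handled by general position, and the loops by open covers of low order.

\subsection{Splitting and merging}

\begin{lemma}\label{split}
Let $g\colon M\to Y$ be an Euler system and $\eps>0$. There is a skeleton $\alpha\colon M\to Y$, all sufficiently small changes of which are $\eps$-close to $g$, with the following property. If $\alpha'$ arises from $\alpha$ by a change in an open set $O$, then there is a zero-sequence of closed trails such that
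\begin{enumerate}
\item together with $\alpha'$ they are edge-disjoint and cover $Y$, and
\item each meets $\alpha'$, and either has diameter less than $\eps$ or lies within $\eps$ of $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subdivide $M$ into intervals $J$ with $\operatorname{diam}g(J)<\eps$. By (T2), we can choose the subdivision points so that their images qualify as corners. Erasing loops in each interval gives $\alpha$.

For the intervals with $g(J)\cap O=\emptyset$, keep the erased loops. Let $P$ be the union of the other sets $g(J)$. Since $g$ is onto, $O\subseteq P$, so the corresponding arcs of $\alpha'$ lie in $P$. Remove their edges from $P$, and apply Lemma~\ref{rest} and Theorem~\ref{euler} to what is left.
\end{proof}

Insert all but finitely many of these closed trails into $\alpha'$, and keep the others as \emph{new circles}. This gives Euler systems on $M\sqcup M'$ whose restrictions to $M$ are arbitrarily close to $\alpha'$.

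\begin{lemma}\label{labels}
Let $g\colon M\to Y$ be an Euler system, $A_1,\dots,A_n\subseteq M$ disjoint closed sets, $\W$ an open cover of $Y$, and $\delta>0$. There is an Euler system $g'$ on some $M\sqcup M'$, arbitrarily close to $g$ on $M$, such that
\begin{enumerate}
\item each new circle is mapped into a member of $\W$,
\item no point lies in three of the sets $g'(A_i)$, and
\item the set of points lying in two of them has only components of diameter less than $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $Y$ by compact sets $K_1,\dots,K_l$, each inside a member of $\W$. We achieve (2) and (3) within $K_1\cup\dots\cup K_j$ by induction on $j$. These properties, like (1), survive sufficiently small perturbations.

Apply Lemma~\ref{split} to the current system with a small $\eps$. Then apply Theorem~\ref{gp} to $K_{j+1}$ and a small neighbourhood $O$ of it. The resulting skeleton satisfies (2) and (3) within $K_1\cup\dots\cup K_{j+1}$, since adding a zero-dimensional compact set to a compact set creates no new non-degenerate subcontinuum. A nearby Euler system completes the step.
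\end{proof}

\begin{lemma}\label{merge}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $g$ be an Euler system on $S^1\sqcup M'$ which is $\delta$-close to an Euler tour $f$ on $S^1$, and whose other circles have diameter less than $\delta$. Let $J_0,\dots,J_k\subseteq S^1$ be disjoint closed intervals. Suppose that each point of a set $F$ is visited by at most $k$ among the intervals $J_i$ and the circles of $M'$. Then some Euler tour $f'$ within $\eps$ of $f$ satisfies $F\cap\bigcap_i f'(J_i)=\emptyset$.
\end{lemma}

\begin{proof}
Consider the intersection graph of the circles of $M'$, with those meeting $g(S^1)$ as roots. Since $g(S^1)$ is $\delta$-dense and $Y$ is uniformly locally arcwise connected, every other circle is joined to $g(S^1)$ by a short arc. Up to its first point in $g(S^1)$, this arc is covered by circles of $M'$. For small $\delta$, Lemma~\ref{forest} therefore groups the circles into trees of small diameter, each with one root.

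Merge the circles of each tree into a single closed trail, and insert it into $g|_{S^1}$. We can parametrise the result $f'$ so that each $f'(J_i)$ is the union of $g(J_i)$ and some of the circles, with no circle used for two values of $i$. Then no point of $F$ lies in all $k+1$ sets $f'(J_i)$.
\end{proof}

\subsection{Three covers}
The \emph{order} of a cover at a point is the number of members containing that point. We use a standard fact, obtained by shrinking and swelling \cite{En}. If $C$ is closed and $\dim C<n$, then every finite open cover has an open shrinking of order at most $n$ on a neighbourhood of $C$. For $n=1$ it suffices that the components of $C$ are smaller than a Lebesgue number of the cover.

\begin{proof}[Proof of Theorem~\ref{generic}]
Fix disjoint closed intervals $J_0,\dots,J_k\subseteq S^1$ with rational ends. The tours with $F\cap\bigcap_i f(J_i)=\emptyset$ form an open set, and it suffices to show that this set is dense. So let $f$ be a tour. Take a finite open cover $\W$ of small mesh and of order at most $k$ on $F$. We make three approximations, each so close that the inclusions arranged earlier persist. Every new circle will be \emph{coloured} by a member of $\W$ that contains it.

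\emph{First}, apply Lemma~\ref{split} to $f$, with $O=\emptyset$. The image of the skeleton is one-dimensional, so $\W$ has a shrinking $\W'=\{W'\}$ of order at most $2$ on a neighbourhood $N_1$ of it. Pass to an Euler system that maps $S^1$ into $N_1$, and whose new circles $B_1,B_2,\dots$ each lie in a member of $\W$. Colour them accordingly.

\emph{Second}, apply Lemma~\ref{labels} with the cover $\W'$, a Lebesgue number of $\W'$, and the sets $J_i$ and $B_j$. Each new circle $C_l$ lies in some $W'$ and gets the colour $W$. Let $\Delta$ be the set of points visited by two of the $J_i$ and $B_j$. By (3), $\W'$ has a shrinking $\W''=\{W''\}$ of order $1$ on a neighbourhood $N_2$ of $\Delta$.

\emph{Third}, apply Lemma~\ref{labels} with the cover $\W''$ and the sets $J_i$, $B_j$ and $C_l$, keeping $\Delta$ inside $N_2$. Each new circle lies in some $W''$ and gets the colour $W$.

For $y\in F$, add the number of intervals $J_i$ visiting $y$ to the number of colours of circles through $y$. We claim that the sum is at most $k$.
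\begin{itemize}
\item If no $J_i$ visits $y$, the sum is at most the order of $\W$ at $y$.
\item If exactly one $J_i$ and no $B_j$ visits $y$, then $y\in N_1$. Every circle through $y$ lies in the set $W'$ belonging to its colour. So the sum is at most $1+2$.
\item If two of the $J_i$ and $B_j$ visit $y$, then no third one does, and no $C_l$ does. As $y\in N_2$, the circles of the third step contribute at most one colour. So the sum is at most $2+1$.
\end{itemize}
Since $k\ge3$, the claim holds. Now merge intersecting circles of the same colour until those of each colour are disjoint. The merged circles still lie in members of $\W$, and Lemma~\ref{merge} gives the required tour.
\end{proof}

\subsection{Proofs of the main results}

\begin{theorem}\label{pointwise}
Let $X$ be finitely branched, let $D$ be as in Section~\ref{secUnfold}, and let $m$ be an even weighting on $D$. Let $F_1,F_2,\ldots\subseteq X$ be closed and finite-dimensional. Then there is a surjection $S^1\to X$ under which each $x\in D$ has at most $m(x)/2$ preimages, and each $x\in F_i\setminus D$ has at most $\max\{3,\dim F_i+1\}$ preimages.
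\end{theorem}

\begin{proof}
Let $\pi\colon Y\to X$ be the unfolding. Fix a terminal $q$ and $\delta>0$. Consider the Euler tours for which each time at $q$ has distance less than $\delta$ from a time inside a leg at $q$. They form an open set. We show that this set is dense.

Apply Lemma~\ref{split} to a given tour, with $\eps$ much smaller than the legs at $q$. By Lemma~\ref{point}, a change in a tiny neighbourhood of $q$ removes all inessential passes through $q$. The closed trails given by Lemma~\ref{split} are too small to contain a leg at $q$. So the new skeleton visits $q$, and each visit uses a leg. Insert the closed trails that contain $q$ at one of these visits, and the others anywhere, in very short total time. The resulting tour lies in our set.

By Lemma~\ref{unfold}, Theorem~\ref{generic} and the Baire category theorem, there is an Euler tour $f$ with two properties. Each point of $\pi^{-1}(F_i)$ has at most $\max\{3,\dim F_i+1\}$ preimages, and each visit to a terminal begins or ends a passage through a leg. For $x\in D$, every component of $f^{-1}(G_x)$ is then an interval that starts with one leg and finishes with another. There are $m(x)$ legs, so there are at most $m(x)/2$ such intervals.

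Collapse to points the intervals on which $\pi\circ f$ is constant. The quotient is a circle, and the induced map is as required.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{finite}]
Necessity was shown in Section~\ref{nec}. For Theorem~\ref{main}, apply Theorem~\ref{pointwise} with $F_1=X$ and the weighting from Lemma~\ref{weights}. For Theorem~\ref{finite}, take $m\equiv2$, so that $m(x)/2=b(x)$, and let the $F_i$ cover $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nocut}]
As $X$ is not a circle, $\mu(X)\ge2$, and so $\mu(X)\ge\dim X+1$ by Section~\ref{nec}. The sum in $(*_k)$ is at most $|S|$, so Theorem~\ref{main} settles the case $\dim X\ge2$.

Let $\dim X=1$. The pair $(X,\emptyset)$ is tame, and its Euler tours are just the surjections $S^1\to X$. As before, it suffices to approximate a surjection by one under which three given disjoint closed intervals $J_i$ have no common value. By Lemma~\ref{split} and Theorem~\ref{gp}, there is a nearby skeleton with short arcs $a_j$ and all loads at most $2$. We may assume that each interval of its subdivision meets at most one $J_i$.

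Cover $X$ by small open sets $U_j\supseteq a_j$. Choose a subordinate partition of unity $(\psi_j)$ such that $\psi_j>0$ on $a_j$, and at most two $\psi_j$ are positive at any point of the skeleton. Since $\dim X=1$, the resulting map to the nerve can be pushed into the $1$-skeleton of the nerve, one simplex at a time, without changing it on the arcs $a_j$. The preimages of the open stars form a cover of order at most $2$ by open sets $V_j$ with $a_j\subseteq V_j\subseteq U_j$.

Cover $X$ by finitely many closed curves, each lying in some $V_j$ and coloured $j$. Merge intersecting curves of the same colour, and insert into $a_j$ those of colour $j$ that meet it. Each point is now visited by at most two among the $J_i$ and the remaining curves. Lemma~\ref{merge} completes the proof.
\end{proof}

\subsection{Outlook}\label{outlook}
The assumption $k\ge3$ was used only in the final count in the proof of Theorem~\ref{generic}. If $X$ satisfies condition (ii) of Theorem~\ref{main} with $k=2$ and has local cut points, our results give only $\mu(X)\le3$.

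\begin{conj}
Theorem~\ref{main} also holds for $k=2$.
\end{conj}

We also leave open whether Theorem~\ref{finite} extends to all countable-dimensional Peano continua. Our category argument needs the finite-dimensional pieces to be closed.

\end{document}
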